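\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Mixing, recurrence, and chaos in 2-D Euler flows]{Mixing, recurrence, and chaos in an exactly solvable family of 2-D Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A perfect two-dimensional (2-D) fluid is expected to relax, by mixing its vorticity, to motions with precompact orbits. In simulations these limit motions look stationary, periodic, or quasi-periodic. Little is known about which motions can actually occur.

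We construct an infinite-dimensional family of exact solutions, made of nested eccentric circles, on which the Euler flow is conjugate to a linear unitary group. The family lives in every planar domain and every flat torus, and every bounded spectrum occurs. Absolutely continuous spectrum gives nonlinear inviscid damping in closed form. Singular continuous spectrum gives behaviour of a new kind. We obtain a smooth solution whose limit set is a Hilbert cube, compact in $C^\infty$, on which the Euler flow is Li--Yorke chaotic. Thus the limit motions of a 2-D fluid need not be almost periodic. We also obtain orbits that are homoclinic in $C^\infty$ to a stationary flow.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The motions of a perfect fluid are geodesics on the group of volume-preserving diffeomorphisms \cite{Ar}. In two dimensions they exist for all times, even if the vorticity is only bounded \cite{Yu}, and the central problem is to describe them as $t\to\infty$. Vorticity is transported, so it cannot be dissipated, but it can be drawn into filaments that vanish from every weak limit. \v Sver\'ak \cite{Sv} and Shnirelman \cite{Sh} conjectured that such mixing is generic, and that the weak limits themselves do not mix any further; see the surveys \cite{DrEl,El,KhMiSh}. The long-time behaviour would then be governed by the solutions with precompact vorticity orbits.

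Our picture of these limit motions comes largely from computations, in particular with Zeitlin's matrix model \cite{Ze}. They end in a few coherent vortices that are at rest or move in a periodic or nearly quasi-periodic way \cite{Sh,MoVi1,MoVi2}. Modin and Perrot \cite{MoPe} proved that the sectional curvature and the Jacobi equations of Zeitlin's model converge to those of the fluid, with the long-time problem as their goal. Convergence of solutions, however, is only known on bounded time intervals.

The rigorous results agree with the computed picture. Near monotone shear flows and point vortices, Gevrey-small perturbations converge weakly to stationary flows, by the inviscid damping theorems of Bedrossian and Masmoudi \cite{BeMa}, Ionescu and Jia \cite{IoJi1,IoJi2}, and Masmoudi and Zhao \cite{MaZh}. Quasi-periodic solutions were constructed by Crouseilles and Faou \cite{CrFa}, by Enciso, Peralta-Salas, and Torres de Lizaur \cite{EnPeTo}, and by Berti, Hassainia, and Masmoudi \cite{BeHaMa}. Franzoi and Montalto \cite{FrMo} constructed almost periodic ones. Wilder dynamics has been found in other settings. Torres de Lizaur \cite{To} proved chaos on manifolds of high dimension, and Suleiman \cite{Su} found a dense orbit in a class of rough, scale-invariant planar flows, which have infinite energy. For 2-D flows of finite energy, every limit set that we know to have been identified consists of almost periodic motions.

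In this paper we ask whether that is a law: must a smooth 2-D flow become almost periodic once it has finished mixing? The answer is no. We obtain it from a family of exact solutions in which the long-time problem can be solved completely.

The family grows out of a known observation. A compactly supported radial vortex is carried along unchanged by a surrounding fluid in rigid motion. For translations this is the idea of \cite{CrFa}, and for rotations it gives the locally radial flows discussed in \cite{EnFeRu}. If the vortex has a rigid core, a second vortex can be placed in the core, and so on. We pass to a continuum of such layers. The result is a nonlinear counterpart of the explicit solution of Smith and Rosenbluth \cite{SmRo} for \emph{linearized} perturbations of a vortex with azimuthal wavenumber one. It differs from the exact solutions in \cite{AbYa,HePr} in that a single solution can carry a continuum of frequencies.

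Section~\ref{sec:euler} fixes the terminology, and Section~\ref{sec:circle} defines the family. The results are stated in Section~\ref{sec:results}, and Section~\ref{sec:prelim} contains the estimates common to their proofs. In Section~\ref{sec:proof-linear} we prove that the Euler equations are linear on the family. In Section~\ref{sec:proof-spectral} we show that mixing, precompactness, and almost periodicity are decided by the spectral type, and that every compactly supported spectral measure occurs. Section~\ref{sec:proof-chaos} answers the question above. There we construct a smooth flow that returns arbitrarily close to its initial state, and also comes arbitrarily close to equilibrium, at arbitrarily late times. We also construct smooth homoclinic orbits. We know of no earlier example of either kind for the 2-D Euler equations.

Our solutions are special, and we use that the metric is flat. The conjectures of \v Sver\'ak and Shnirelman hold within the family, but we do not settle them in general.

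\section{Euler's equations on a flat surface}\label{sec:euler}

Let $M$ be a smooth bounded planar domain or a flat torus. After rescaling, $M$ contains the unit disc $\D$. The Euler equations are
\begin{equation}\label{eq:euler}
  \dot u+u\cdot\nabla u=-\nabla p,\qquad \operatorname{div}u=0,
\end{equation}
with $u$ tangent to $\partial M$. If the initial vorticity $\omega=\curl u$ is bounded, there is a unique global solution with bounded vorticity \cite{Yu}, which we write $S_tu$. Its flow $\gamma_t$ is a geodesic for the $L^2$ metric on the area-preserving maps, and $\omega(t)=\omega(0)\circ\gamma_t^{-1}$. In particular, the \emph{enstrophy} $\norm{\omega}_{L^2}^2$ is conserved.

The \emph{limit set} of $u$ is
\[
  \Lambda_+(u)=\{v : S_{t_n}u\to v\text{ uniformly for some }t_n\to+\infty\}.
\]
In terms of vorticity it is the usual weak-$*$ limit set. We say that $u$ has a \emph{precompact orbit} if $\{\omega(t):t\in\R\}$ is precompact in $L^2$. The two conjectures above can then be stated as follows (\emph{cf.}~\cite[Sec.~4.2]{El}).
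\begin{itemize}
  \item[(R1)] Every element of every limit set has a precompact orbit.
  \item[(R2)] A generic initial datum does not have a precompact orbit.
\end{itemize}

A map from $\R$ to a Banach space is \emph{almost periodic} if it is a uniform limit of trigonometric polynomials, or equivalently if it is continuous and its translates are precompact for uniform convergence. Stationary, periodic, and quasi-periodic solutions are all almost periodic.

\section{Circle flows}\label{sec:circle}

We identify $\R^2$ with $\C$ and write $v\cdot w=\operatorname{Re}(\bar vw)$. For $x\neq0$ we put $r=\abs x$ and $\mathbf e=x/r=e^{i\theta}$.

\subsection{Nested circles}
For $f\in L^\infty((0,1);\C)$ let
\[
  c_f(r)=-\int_r^1f(s)\,ds\quad(0\le r\le1),\qquad c_f(r)=0\quad(r\geq1).
\]
Let $\B_\kappa=\{a:\norm a_{L^\infty}\le\kappa\}$ and $\B=\bigcup_{\kappa<1}\B_\kappa$. The set $\B_\kappa$ is weak-$*$ compact, and its weak-$*$ topology is given by the metric
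\[
  d(a,b)=\norm{c_a-c_b}_{L^\infty}.
\]
To $a\in\B_\kappa$, with $\kappa<1$, we associate the map
\[
  F_a(x)=x+c_a(\abs x).
\]
It is the identity plus a $\kappa$-Lipschitz map. Hence it is a bi-Lipschitz homeomorphism of $\C$, and $F_a^{-1}$ has Lipschitz constant at most $1/(1-\kappa)$. It fixes the exterior of $\D$, so it preserves $\D$. Thus $\D$ is filled by the nested circles of radius $r$ and centre $c_a(r)$. We call $a=c_a'$ the \emph{offset}.

\subsection{The velocity fields}
Let $\Omega\colon[0,1]\to\R$ be Lipschitz and let $a\in\B$. The \emph{circle flow} $u_{\Omega,a}$ is the vector field on $\overline\D$ defined by
\begin{equation}\label{eq:def}
  u_{\Omega,a}\big(F_a(x)\big)=c_{i\Omega a}(\abs x)+i\Omega(\abs x)\,x .
\end{equation}
On each of the circles it is a rigid motion, with angular velocity $\Omega(r)$. The field depends linearly on $\Omega$ and nonlinearly on $a$. For $a=0$ it is the stationary radial vortex $i\Omega(\abs z)z$. If $\Omega(1)=0$ it vanishes on $\partial\D$, and we then extend it by zero to $M$.

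\section{Long-time results}\label{sec:results}

\subsection{Linearization}
The first result says that the circle flows form an invariant family, on which the dynamics is linear.

\begin{theorem}\label{thm:linear}
Let $\Omega$ be Lipschitz, let $a\in\B$, and put $a_t=e^{it\Omega}a$. Then the Euler flow in $\D$ satisfies
\[
  S_tu_{\Omega,a}=u_{\Omega,a_t}\qquad(t\in\R),
\]
and the particle trajectories are
\begin{equation}\label{eq:traj}
  \gamma_t\big(F_a(x)\big)=e^{it\Omega(\abs x)}x-\int_{\abs x}^1e^{it\Omega(s)}a(s)\,ds .
\end{equation}
If $\Omega(1)=0$, the same holds for the Euler flow in $M$.
\end{theorem}

For example, $\Omega=r^2$ and $a=\kappa r$, with any $0<\kappa<1$, give the trajectories
\begin{equation}\label{eq:example}
  z(t)=re^{i(\theta+tr^2)}+\frac{\kappa}{2it}\big(e^{itr^2}-e^{it}\big).
\end{equation}
This solution is real analytic, since the centres are analytic functions of $r^2$. Its velocity converges to that of the vortex $\omega=4\abs z^2$ at the rate $1/t$ (Lemma~\ref{lem:cont}), but its vorticity converges only weakly (Theorem~\ref{thm:spectral}).

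\begin{remark}
The theorem has a simple meaning in Arnold's geometry. Fix $a$, and let $\Gamma_a(\phi)$ be the time-one map \eqref{eq:traj} for $\Omega=\phi$. Then $\Gamma_a(\phi+t\Omega)=\Gamma_{e^{i\phi}a}(t\Omega)\circ\Gamma_a(\phi)$, so $\Gamma_a$ maps every straight line to a geodesic. By \eqref{eq:energy} below, the speed of this geodesic does not depend on $\phi$. Each nested family of circles therefore defines an infinite-dimensional flat, totally geodesic family of fluid configurations.
\end{remark}

\subsection{Mixing and spectral type}
The dynamics in Theorem~\ref{thm:linear} is the unitary group generated by multiplication with $\Omega$. Let $E$ be the union of the countably many level sets of $\Omega$ that have positive measure. The \emph{singular part} and the \emph{pure point part} of an offset $a$ are
\[
  a^{\mathrm s}=a\,\mathbf 1_{\{\Omega'=0\}},\qquad a^{\mathrm p}=a\,\mathbf 1_E .
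\]

\begin{theorem}\label{thm:spectral}
Let $u,u^{\mathrm s},u^{\mathrm p}$ be the circle flows with angular velocity $\Omega$ and offsets $a,a^{\mathrm s},a^{\mathrm p}$.
\begin{enumerate}
\item[(i)] $\norm{S_tu-S_tu^{\mathrm s}}_{L^\infty}\to0$ as $t\to\pm\infty$. The field $u^{\mathrm s}$ and all elements of $\Lambda_+(u)$ have precompact orbits.
\item[(ii)] Every $v\in\Lambda_+(u)$ has lost the same amount of enstrophy,
\[
  \norm{\curl u}_{L^2}^2-\norm{\curl v}_{L^2}^2
  =2\pi\int_0^1\Big(\frac1{\sqrt{1-\abs a^2}}-1\Big)\,(\Omega')^2\,r^3\,dr .
\]
The orbit of $u$ is precompact if and only if $a\Omega'=0$ almost everywhere.
\item[(iii)] The solution $S_tu^{\mathrm p}$ is almost periodic in the uniform norm, and
\[
  \lim_{T\to\infty}\frac1T\int_0^T\norm{S_tu-S_tu^{\mathrm p}}_{L^\infty}dt=0 .
\]
\end{enumerate}
\end{theorem}

Thus (R1) holds for circle flows. So does (R2), since $a\Omega'\not\equiv0$ is an open and dense condition in $W^{1,\infty}\times\B$ for the norm topology. Also, every vortex $u_{\Omega,0}$ with non-constant $\Omega$ is the limit, as $t\to\pm\infty$, of solutions that mix: take $a\neq0$ supported in $\{\Omega'\neq0\}$. No stability or monotonicity of the vortex is needed. In Appendix~\ref{sec:periodic} we show that these mixing solutions are limits of time-periodic ones.

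Between mixing and almost periodicity, Theorem~\ref{thm:spectral} leaves room for singular continuous spectrum. The next result shows that all of it is realized.

\begin{theorem}\label{thm:universal}
Let $\sigma$ be a compactly supported probability measure on $\R$, and let $B_\sigma$ be the closed unit ball of $L^\infty(\sigma;\C)$ with the weak-$*$ topology. There is a homeomorphism $H$ from $B_\sigma$ onto a set of Lipschitz velocity fields on $M$, with the uniform topology, such that
\[
  S_tH(f)=H(e^{it\lambda}f),
\]
where $\lambda$ is the variable on $\R$. In the solution $S_tH(1)$, one particle follows the path $-\frac18\int e^{it\lambda}\,d\sigma(\lambda)$. The orbit of $H(1)$ is precompact if and only if $\sigma$ is singular.
\end{theorem}

\subsection{Recurrence, chaos, and homoclinic orbits}
Singular continuous spectrum is not an effect of low regularity. Our main result is that it occurs for solutions whose derivatives of all orders stay bounded for all time.

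\begin{theorem}\label{thm:chaos}
There are two sets $\K_1,\K_2$ of smooth, compactly supported velocity fields on $M$ with the following properties. Each $\K_j$ is invariant under the Euler flow, compact in $C^\infty$, and homeomorphic to the Hilbert cube $[0,1]^{\mathbb N}$, and it contains a stationary solution $\bar u_j$. Moreover:
\begin{enumerate}
\item[(i)] There is $u^*\in\K_1$ with $\Lambda_+(u^*)=\K_1$.
\item[(ii)] There are sequences $t_n,s_n\to+\infty$ such that, for every $u\in\K_1$,
\[
  S_{t_n}u\to u\quad\text{and}\quad S_{s_n}u\to\bar u_1\qquad\text{in }C^\infty .
\]
\item[(iii)] If $u\in\K_1\setminus\{\bar u_1\}$, there is no almost periodic map $v\colon\R\to L^2$ with $\norm{S_tu-v(t)}_{L^2}\to0$ as $t\to+\infty$.
\item[(iv)] Every $u\in\K_2\setminus\{\bar u_2\}$ is homoclinic: $S_tu\to\bar u_2$ in $C^\infty$ as $t\to\pm\infty$.
\end{enumerate}
\end{theorem}

By (i) and (iii), the word ``precompact'' in (R1) cannot be strengthened to ``almost periodic'', even for smooth data. By (ii), \emph{any} two distinct $u,v\in\K_1$ satisfy
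\[
  \liminf_{t\to\infty}\norm{S_tu-S_tv}_{C^k}=0\quad\text{for all }k,\qquad
  \limsup_{t\to\infty}\norm{S_tu-S_tv}_{L^2}>0 .
\]
This is chaos in the sense of Li and Yorke \cite{LiYo}. It is intermittent: the proof of (iii) shows that the fluid spends most of its time near $\bar u_1$, although it always comes back to its initial state. For abstract dynamical systems, behaviour of this type goes back to Katznelson and Weiss \cite{KaWe}.

\section{Kinematics and preliminary estimates}\label{sec:prelim}

We need three facts about the fields \eqref{eq:def}. The first gives their vorticity, energy, and enstrophy.

\begin{lemma}\label{lem:kin}
The field $u=u_{\Omega,a}$ is Lipschitz, divergence free, and tangent to $\partial\D$. For almost every $x$,
\begin{equation}\label{eq:Du}
  Du(F_a(x))\,v=i\Omega\,v+\tau\,(v\cdot\mathbf e)\,i\mathbf e,\qquad
  \tau=\frac{r\Omega'}{1+a\cdot\mathbf e},
\end{equation}
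where $\Omega,\Omega',a$ are evaluated at $r$. In particular $\omega\circ F_a=2\Omega+\tau$. Furthermore,
\begin{align}
  \norm u_{L^2}^2&=2\pi\int_0^1\Omega^2r^3\,dr,\label{eq:energy}\\
  \norm\omega_{L^2}^2&=2\pi\int_0^1\Big(4\Omega^2+4r\Omega\Omega'+\frac{r^2(\Omega')^2}{\sqrt{1-\abs a^2}}\Big)\,r\,dr .\label{eq:enstrophy}
\end{align}
\end{lemma}

\begin{proof}
Let $U=u\circ F_a$ be the right-hand side of \eqref{eq:def}. It is Lipschitz, hence so is $u$. On $\partial\D$ we have $u(z)=i\Omega(1)z$. For almost every $r$, both $F_a$ and $U$ are differentiable on the circle $\abs x=r$, with
\begin{equation}\label{eq:DF}
  DF_a\,\mathbf e=\mathbf e+a,\qquad DF_a\,i\mathbf e=i\mathbf e,\qquad \det DF_a=1+a\cdot\mathbf e,
\end{equation}
and
\[
  DU\,\mathbf e=i\Omega\,(\mathbf e+a)+r\Omega'\,i\mathbf e,\qquad DU\,i\mathbf e=i\Omega\,(i\mathbf e).
\]
The chain rule gives \eqref{eq:Du} for $v=\mathbf e+a$ and $v=i\mathbf e$, which form a basis. Both terms in \eqref{eq:Du} are trace free, and they contribute $2\Omega$ and $\tau$ to the curl.

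Now change variables by $F_a$. Formula \eqref{eq:enstrophy} follows from
\[
  \int_0^{2\pi}\frac{d\theta}{1+a\cdot\mathbf e}=\frac{2\pi}{\sqrt{1-\abs a^2}} .
\]
For \eqref{eq:energy} put $b=c_{i\Omega a}$. Since $\int_0^{2\pi}(a\cdot\mathbf e)\,\mathbf e\,d\theta=\pi a$ and $b'=i\Omega a$,
\[
  \int_0^{2\pi}\abs{b+i\Omega r\mathbf e}^2(1+a\cdot\mathbf e)\,r\,d\theta
  =2\pi\Omega^2r^3+\pi\big(r^2\abs b^2\big)' .
\]
The last term integrates to zero because $b(1)=0$.
\end{proof}

The second fact is that the velocity depends continuously on the offset in the weak-$*$ topology.

\begin{lemma}\label{lem:cont}
For $a,b\in\B_\kappa$ with $\kappa<1$, and Lipschitz $\Omega,\tilde\Omega$,
\[
  \lVert u_{\Omega,a}-u_{\tilde\Omega,b}\rVert_{L^\infty}\le C\,d(a,b)+\lVert\Omega-\tilde\Omega\rVert_{L^\infty},
\]
where $C$ depends only on $\kappa$ and $L=\norm\Omega_{L^\infty}+\norm{\Omega'}_{L^\infty}$.
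\end{lemma}

\begin{proof}
From \eqref{eq:def} we have $\norm{u_{\Omega,b}}_{L^\infty}\le\norm\Omega_{L^\infty}$. By linearity in $\Omega$ we may therefore assume $\tilde\Omega=\Omega$. Integration by parts gives
\[
  c_{i\Omega f}(r)=i\Omega(r)c_f(r)+\int_r^1i\Omega'c_f\,ds .
\]
So the maps $u_{\Omega,a}\circ F_a$ and $u_{\Omega,b}\circ F_b$ differ by at most $L\,d(a,b)$. Both are $2L$-Lipschitz, and $\lvert F_a^{-1}-F_b^{-1}\rvert\le d(a,b)/(1-\kappa)$.
\end{proof}

The third fact is that the velocity determines the circles along which the fluid shears.

\begin{lemma}\label{lem:inj}
Let $\Omega$ be monotone on $[0,R]$, where $R\le1$, and let $a,b\in\B$ vanish on $(R,1)$. If $u_{\Omega,a}=u_{\Omega,b}$, then $c_a(r)=c_b(r)$ for every $r<R$ such that $\Omega\neq\Omega(r)$ on $(r,R]$.
\end{lemma}

\begin{proof}
Changing the sign of $\Omega$ if necessary, assume it is nondecreasing on $[0,R]$. The map $F_a$ preserves the disc $\abs z\le R$, and we work in that disc. There $\tau\geq0$, and by \eqref{eq:Du} the symmetric part of $Du$ has eigenvalues $\pm\tau/2$. Hence $u$ determines $\tau\circ F_a^{-1}$, and with it the continuous function
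\[
  \Omega(\lvert F_a^{-1}\rvert)=\tfrac12\big(\omega-\tau\circ F_a^{-1}\big).
\]
The set where this function is at most $\Omega(r)$ is the closed disc of radius $r$ and centre $c_a(r)$.
\end{proof}

\section{Proof of the linearization}\label{sec:proof-linear}

Here we prove Theorem~\ref{thm:linear}, by exhibiting the pressure. Put $u(t)=u_{\Omega,a_t}$ and $c(t,r)=c_{a_t}(r)$. Then
\[
  \dot c=c_{i\Omega a_t},\qquad \partial_r\ddot c=-\Omega^2a_t,\qquad \ddot c(t,1)=0 .
\]
Define $\gamma_t$ by \eqref{eq:traj}. That is,
\[
  \gamma_t(F_a(x_0))=F_{a_t}(x)=c(t,r)+x,\qquad x=e^{it\Omega(r)}x_0,\quad r=\abs{x_0} .
\]
Each $\gamma_t$ is a bi-Lipschitz homeomorphism of $\overline\D$. The velocity of this trajectory is $\dot c+i\Omega x$, which equals $u(t,F_{a_t}(x))$ by \eqref{eq:def}. So $\gamma_t$ is the flow of $u$. The acceleration of the trajectory is $\ddot c-\Omega^2x$.

Since $d(a_t,a_s)\le\norm\Omega_{L^\infty}\abs{t-s}$, Lemmas~\ref{lem:kin} and~\ref{lem:cont} show that $u$ is Lipschitz in space and time. The chain rule therefore gives, for almost every $(t,x)$,
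\begin{equation}\label{eq:acc}
  (\dot u+u\cdot\nabla u)\big(t,F_{a_t}(x)\big)=\ddot c-\Omega^2x .
\end{equation}

Now define a Lipschitz function $p$ by
\[
  p\big(t,F_{a_t}(x)\big)=P(t,x)=-\ddot c(t,r)\cdot x-\int_r^1\big(\Omega(s)^2s-\ddot c(t,s)\cdot a_t(s)\big)\,ds .
\]
Its derivatives in the directions $\mathbf e$ and $i\mathbf e$ are
\begin{align*}
  DP\,\mathbf e&=\Omega^2a_t\cdot x-\ddot c\cdot\mathbf e+\Omega^2r-\ddot c\cdot a_t
   =(\Omega^2x-\ddot c)\cdot(\mathbf e+a_t),\\
  DP\,i\mathbf e&=-\ddot c\cdot i\mathbf e=(\Omega^2x-\ddot c)\cdot i\mathbf e .
\end{align*}
Comparison with \eqref{eq:DF} gives $\nabla p\circ F_{a_t}=\Omega^2x-\ddot c$. Together with \eqref{eq:acc} and Lemma~\ref{lem:kin}, this shows that $(u,p)$ solves \eqref{eq:euler}. The vorticity is bounded, so $u(t)=S_tu(0)$ by uniqueness.

The pressure vanishes on $\partial\D$, and so does $u$ if $\Omega(1)=0$. In that case both extend by zero to Lipschitz functions that solve \eqref{eq:euler} in $M$. \qed

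\section{Proof of the spectral results}\label{sec:proof-spectral}

\subsection{The three spectral types}
We prove Theorem~\ref{thm:spectral}. Let $a\in\B_\kappa$. For $\norm f_{L^\infty}\le1$ and $r\in[0,1]$,
\begin{equation}\label{eq:fourier}
  c_{e^{it\Omega}f}(r)=-\int e^{it\lambda}\,d\mu_{f,r}(\lambda),\qquad \mu_{f,r}=\Omega_*\big(f\,\mathbf 1_{(r,1)}\,ds\big).
\end{equation}
The left-hand side is $1$-Lipschitz in $r$. So for every integer $m\geq1$,
\begin{equation}\label{eq:grid}
  \norm{c_{e^{it\Omega}f}}_{L^\infty}\le\frac1m+\sum_{j=0}^{m-1}\abs{c_{e^{it\Omega}f}(j/m)} .
\end{equation}

(i) Take $f=a-a^{\mathrm s}$. If $Z\subset\R$ is a null set, the area formula gives $\int_{\Omega^{-1}(Z)}\abs{\Omega'}\,dr=0$. Hence the measures $\mu_{f,r}$ are absolutely continuous. The Riemann--Lebesgue lemma, \eqref{eq:grid}, and Lemma~\ref{lem:cont} give the asserted convergence.

Next consider
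\[
  \mathcal S=\{u_{\Omega,b}: b\in\B_\kappa,\ b\,\Omega'=0\}.
\]
This set is invariant by Theorem~\ref{thm:linear} and compact in the uniform topology by Lemma~\ref{lem:cont}. It contains $u^{\mathrm s}$, and therefore $\Lambda_+(u)$. By \eqref{eq:enstrophy} the enstrophy is constant on $\mathcal S$. Along a uniformly convergent sequence in $\mathcal S$ the vorticities thus converge weakly with constant norm, hence strongly in $L^2$. So all orbits in $\mathcal S$ are precompact.

(ii) The formula follows from \eqref{eq:enstrophy} and $v\in\mathcal S$. If $a\Omega'=0$, then $u\in\mathcal S$. Otherwise the loss is positive, and no sequence $\omega(t_n)$ with $t_n\to+\infty$ converges in $L^2$.

(iii) Let $\lambda_j$ be the values of $\Omega$ on $E$. The series
\[
  e^{it\Omega}a^{\mathrm p}=\sum_je^{it\lambda_j}\,a\,\mathbf 1_{\{\Omega=\lambda_j\}}
\]
converges in $L^1$, uniformly in $t$, so its sum is almost periodic. By Lemma~\ref{lem:cont} the map $b\mapsto u_{\Omega,b}$ is Lipschitz on $\B_\kappa$ from $L^1$ to $L^\infty$. Hence $S_tu^{\mathrm p}$ is almost periodic. For $f=a-a^{\mathrm p}$ the measures $\mu_{f,r}$ have no atoms. By Wiener's lemma the mean square of \eqref{eq:fourier} over $[0,T]$ tends to zero, and we conclude by \eqref{eq:grid} and Lemma~\ref{lem:cont}. \qed

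\subsection{Realization of a given spectral measure}
We prove Theorem~\ref{thm:universal}. Choose $L$ with $\operatorname{supp}\sigma\subset(-L,L)$, and put
\[
  \nu=\frac14\Big(\sigma+\frac{\mathbf 1_{[-L,L]}\,d\lambda}{2L}\Big),\qquad h=\frac14\frac{d\sigma}{d\nu}\in[0,1].
\]
The measure $\nu$ has mass $1/2$. On $[0,1/2]$ let $\Omega$ be its quantile function, that is, the nondecreasing function with $\Omega_*(dr)=\nu$. It is $8L$-Lipschitz because $\nu\geq d\lambda/(8L)$ on $[-L,L]$. Extend $\Omega$ affinely to $[1/2,1]$ with $\Omega(1)=0$. For $f\in B_\sigma$ define
\[
  a^f=\tfrac12\,\mathbf 1_{(0,1/2)}\,(fh)\circ\Omega\in\B_{1/2},\qquad H(f)=u_{\Omega,a^f}.
\]
Then $\Omega_*(a^fdr)=\frac18f\sigma$. Theorem~\ref{thm:linear} gives $S_tH(f)=H(e^{it\lambda}f)$, and \eqref{eq:traj} with $x=0$ gives the particle path.

For $g\in L^1(0,1/2)$, the measure $\Omega_*(g\,dr)$ has a density $\tilde g\in L^1(\nu)\subset L^1(\sigma)$, and $\int a^fg\,dr=\frac18\int f\tilde g\,d\sigma$. So $f\mapsto a^f$ is weak-$*$ continuous, and $H$ is continuous by Lemma~\ref{lem:cont}. Lemma~\ref{lem:inj}, with $R=1/2$ and $r=\nu([-L,\lambda])$, shows that $H(f)$ determines $\int_{(\lambda,\infty)}f\,d\sigma$ for all $\abs\lambda<L$. Hence $H$ is injective. Since $B_\sigma$ is compact, $H$ is a homeomorphism onto its image.

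Finally, for $f=1$ we have $\int_0^1\lvert a^f\Omega'\rvert\,dr=\frac12\int_{-L}^Lh\,d\lambda$. This vanishes exactly when $\sigma$ is singular, so the last claim follows from Theorem~\ref{thm:spectral}(ii). \qed

\section{Proof of recurrence, chaos, and homoclinic orbits}\label{sec:proof-chaos}

We now prove Theorem~\ref{thm:chaos}. The offset is placed on a Cantor set of positive measure, and all the shear is placed in the gaps of this set. One parameter is left free in each gap. We show that a Baire generic choice of the parameters yields $\K_1$, whereas a random choice yields $\K_2$. Both devices are classical in the harmonic analysis of thin sets: category produces Kronecker sets \cite{Kau}, and randomness produces singular measures with decaying Fourier transform \cite{Kah}. We prove the versions that we need.

\subsection{Smooth circle flows on a Cantor set}
Start from $[\frac14,\frac34]$. At step $n\geq1$, remove from each of the $2^{n-1}$ remaining intervals the open middle interval of length $4^{-n}/2$. The removed intervals are the \emph{gaps of generation $n$}. We count $(\frac34,1)$ as the gap of generation $0$, and write $n(G)$ for the generation of a gap $G$. What remains is a Cantor set $K$ of measure $\abs K=1/4$. The $2^n$ intervals left after step $n$ divide $K$ into pieces $K_{n,1},\dots,K_{n,2^n}$ of equal measure, numbered from right to left.

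Fix a smooth function $\chi$ that equals $1$ on $(-\infty,\frac13]$, equals $0$ on $[\frac23,\infty)$, and decreases strictly in between. For a gap $G=(g,g+\ell)$ let $\chi_G(r)=\chi((r-g)/\ell)$. With $\varepsilon_n=2^{-n^2}$, define
\[
  \mathcal P=\prod_G\,[0,\varepsilon_{n(G)}],\qquad
  \Omega_\delta=\sum_G\delta_G\chi_G\quad(\delta\in\mathcal P).
\]
The space $\mathcal P$ is compact and metrizable in the product topology. There are at most $2^n$ gaps of generation $n$, and for these $\norm{\chi_G}_{C^k}\le C_k4^{nk}$. Since
\begin{equation}\label{eq:sum}
  \sum_n2^n4^{nk}\varepsilon_n<\infty\qquad\text{for every }k,
\end{equation}
the series converges in $C^\infty$, uniformly in $\delta$. So $\Omega_\delta$ is smooth and depends continuously on $\delta$. It is nonincreasing, with $0\le\Omega_\delta\le2$ and $\Omega_\delta(1)=0$.

Call $\delta$ \emph{positive} if $\delta_G>0$ for all $G$. Then $\Omega_\delta$ is injective on $K$, because any two points of $K$ are separated by a gap. Put
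\[
  Q=\{a:\abs a\le\tfrac12\mathbf 1_K\},\qquad \K(\delta)=\{u_{\Omega_\delta,a}:a\in Q\}.
\]

\begin{proposition}\label{prop:smooth}
The set $\K(\delta)$ is invariant and consists of smooth fields with compact support in $\D$. If $\delta$ is positive, then $a\mapsto u_{\Omega_\delta,a}$ is a homeomorphism from $(Q,d)$ onto $\K(\delta)$ with the $C^\infty$ topology, and $\K(\delta)$ is homeomorphic to the Hilbert cube.
\end{proposition}

\begin{proof}
Invariance follows from Theorem~\ref{thm:linear}. For $a\in Q$, the function $c_a$ has a constant value $c_a(G)$ on each gap. Let $v_G(z)=i\chi_G(\abs z)z$. We claim that
\begin{equation}\label{eq:series}
  u_{\Omega_\delta,a}(z)=\sum_G\delta_G\,v_G\big(z-c_a(G)\big).
\end{equation}
By linearity and Lemma~\ref{lem:cont}, it suffices to show that $u_{\chi_G,a}(z)=v_G(z-c_a(G))$. Let $z=F_a(x)$, and use \eqref{eq:def} and the nesting of the circles.
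\begin{itemize}
\item If $r\geq\sup G$, then $\abs{z-c_a(G)}\geq\sup G$, and both sides vanish.
\item If $r\in G$, then $c_{i\chi_Ga}(r)=0$ and $z-c_a(G)=x$. Both sides equal $i\chi_G(r)x$.
\item If $r\le\inf G$, then $c_{i\chi_Ga}(r)=i(c_a(r)-c_a(G))$ and $\abs{z-c_a(G)}\le\inf G$. Both sides equal $i(z-c_a(G))$.
\end{itemize}
This proves \eqref{eq:series}. Its terms are smooth, supported in $\abs z\le11/12$, and continuous as maps from $(Q,d)$ to $C^\infty$. By \eqref{eq:sum} the series converges in $C^\infty$, uniformly in $a$. So the fields are smooth, and the map is continuous.

Let $\delta$ be positive and suppose that $a,b\in Q$ give the same field. Lemma~\ref{lem:inj}, with $R=1$, applies at the midpoint of each gap. Thus $c_a=c_b$ on all gaps. Their union is dense in $[\frac14,1]$, so $a=b$. Since $Q$ is compact, the map is a homeomorphism.

Finally, $a\mapsto c_a$ identifies $Q$ with an infinite-dimensional compact convex subset of $L^2(0,1)$. By Keller's theorem \cite{Ke}, every such set is homeomorphic to the Hilbert cube.
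\end{proof}

\begin{remark}
The vorticity gradients of the terms in \eqref{eq:series} have disjoint supports, and the dynamics only translates these terms. Hence all the norms $\norm{\nabla^k\omega}_{L^p}$ are exactly conserved on $\K(\delta)$. The solutions in Theorem~\ref{thm:chaos} create no small scales at all.
\end{remark}

\subsection{Generic parameters}
Let $\Phi$ be the countable set of functions $\phi\colon K\to\C$ whose values are roots of unity and which, for some $n$, are constant on every $K_{n,j}$. We extend them by zero outside $K$.

\begin{lemma}\label{lem:dense}
The set $\frac12\Phi$ is dense in $(Q,d)$.
\end{lemma}

\begin{proof}
Let $a\in Q$. The mean of $2a$ over $K_{n,j}$ lies in the closed unit disc, so it is the midpoint of two numbers of modulus one. Let $\phi$ take these two values on the two pieces of step $n+1$ that make up $K_{n,j}$. Then $a-\frac12\phi$ has integral zero on each $K_{n,j}$, whence $d(a,\frac12\phi)\le2^{-n}$. It remains to approximate the values by roots of unity.
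\end{proof}

\begin{lemma}\label{lem:baire}
There is a positive $\delta\in\mathcal P$ with the following property. For every $\phi\in\Phi$ there is a sequence $t_m\to+\infty$ such that $e^{it_m\Omega_\delta}\to\phi$ uniformly on $K$.
\end{lemma}

\begin{proof}
The sets $\{\delta_G>0\}$ are open and dense in $\mathcal P$, and the sets
\[
  \mathcal U_{\phi,m}=\Big\{\delta:\ \sup_K\lvert e^{it\Omega_\delta}-\phi\rvert<\frac1m\ \text{ for some }t>m\Big\}
\]
are open. By Baire's theorem it suffices to show that each $\mathcal U_{\phi,m}$ is dense.

Let $G_1,\dots,G_{2^n}$ be the gaps of generation at most $n$, from right to left, so that $G_j$ lies immediately to the right of $K_{n,j}$. Any nonempty open subset of $\mathcal P$ contains, for all large $n$, a set of the form
\[
  \{\delta:\ \delta_{G_j}\in J_j\text{ for }1\le j\le2^n\},
\]
where the $J_j\subset[0,\varepsilon_{n(G_j)}]$ are intervals of positive length. Take $n$ so large that $\phi$ has a constant value $\phi_j$ on $K_{n,j}$, and put $\phi_0=1$. Take $t>m$ with $t\abs{J_j}>2\pi$ for all $j$. We can then choose $\delta_{G_j}\in J_j$ with $e^{it\delta_{G_j}}=\phi_j/\phi_{j-1}$. Set all other coordinates to zero. On $K_{n,j}$ we get $\Omega_\delta=\delta_{G_1}+\dots+\delta_{G_j}$, and so $e^{it\Omega_\delta}=\phi_j$.
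\end{proof}

Take this $\delta$, write $\Omega=\Omega_\delta$, and define
\[
  \K_1=\K(\delta),\qquad \bar u_1=u_{\Omega,0},\qquad u^*=u_{\Omega,\frac12\mathbf 1_K}.
\]
By Theorem~\ref{thm:linear} and Proposition~\ref{prop:smooth}, the Euler flow on $\K_1$ is conjugate to the flow $a\mapsto e^{it\Omega}a$ on $Q$.

\begin{proof}[Proof of Theorem~\ref{thm:chaos}(i)--(iii)]
The set of limit points of $\frac12e^{it\Omega}\mathbf 1_K$ as $t\to+\infty$ is closed, and it contains $\frac12\Phi$ by Lemma~\ref{lem:baire}. By Lemma~\ref{lem:dense} it is all of $Q$. This proves (i).

Lemma~\ref{lem:baire} gives $t_n\to+\infty$ with $e^{it_n\Omega}\to1$ uniformly on $K$. Since $0\in Q$, the previous paragraph gives $s_n\to+\infty$ with $e^{is_n\Omega}\mathbf 1_K\to0$ weak-$*$. Multiplying by any $a\in Q$, we find that $e^{it_n\Omega}a\to a$ and $e^{is_n\Omega}a\to0$ in $Q$. This proves (ii).

Since $\Omega$ is injective on $K$, the set $E\cap K$ is countable, so $a^{\mathrm p}=0$ for all $a\in Q$. By Theorem~\ref{thm:spectral}(iii), the time average of $\norm{S_tu-\bar u_1}_{L^2}$ is zero for every $u\in\K_1$. Suppose that $S_tu-v(t)\to0$ in $L^2$, with $v$ almost periodic. Then $\norm{v(t)-\bar u_1}_{L^2}$ is a nonnegative almost periodic function with mean zero, so it vanishes identically. Thus $S_tu\to\bar u_1$, and (ii) forces $u=\bar u_1$. This proves (iii).
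\end{proof}

\subsection{Random parameters}
Now let the $\delta_G$ be independent, each uniformly distributed in $[0,\varepsilon_{n(G)}]$. Then $\delta$ is almost surely positive. Put
\[
  \beta(t)=\frac1{\abs K}\int_Ke^{it\Omega_\delta(r)}\,dr .
\]

\begin{lemma}\label{lem:random}
Almost surely, $\beta(t)\to0$ as $t\to\pm\infty$.
\end{lemma}

\begin{proof}
Fix $n\geq1$ and $t\geq T_n\coloneqq n/\varepsilon_n$. Let $G_1,\dots,G_N$, where $N=2^{n-1}$, be the gaps of generation exactly $n$, from right to left. They cut $K$ into $N+1$ parts, each of measure at most $\abs K/N$. Condition on the parameters of all other generations. Then
\[
  \beta(t)=\sum_{j=0}^Nw_jX_j,\qquad X_0=1,\quad X_j=e^{it(\delta_{G_1}+\dots+\delta_{G_j})},
\]
where the $w_j$ are constants with $\abs{w_j}\le1/N\le1/n$. The expectation $q$ of $e^{it\delta_{G_j}}$ satisfies $\abs q\le2/(t\varepsilon_n)\le2/n$. Therefore
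\[
  \abs{\beta(t)}\le\frac3n+\abs Y,\qquad Y=\sum_{j=1}^Nw_j(X_j-qX_{j-1}).
\]
The terms of $Y$ are martingale differences bounded by $2/N$. Azuma's inequality, applied to the real and imaginary parts of $Y$ at the level $1/n$, gives
\[
  \mathbb P\big(\abs{\beta(t)}>5/n\big)\le4\exp\Big(-\frac{N}{8n^2}\Big).
\]

Apply this to the points $t=T_n+k/n$, $k=0,1,\dots$, that lie in $[T_n,T_{n+1}]$. There are at most $nT_{n+1}$ of them, and
\[
  \sum_nn(n+1)\,2^{(n+1)^2}\exp\big(-2^{n-4}/n^2\big)<\infty .
\]
By the Borel--Cantelli lemma, almost surely $\abs\beta\le5/n$ at all these points for all large $n$. The function $\beta$ is $2$-Lipschitz, so $\abs\beta\le7/n$ on $[T_n,T_{n+1}]$. Finally, $\beta(-t)=\overline{\beta(t)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}(iv)]
Fix a positive $\delta$ as in Lemma~\ref{lem:random}, and put $\Omega=\Omega_\delta$, $\K_2=\K(\delta)$, and $\bar u_2=u_{\Omega,0}$. Since $\Omega$ is injective on $K$, the Stone--Weierstrass theorem shows that the functions $e^{is\Omega}$, $s\in\R$, span a dense subspace of $C(K)$, and hence of $L^1(K)$. For each $s$,
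\[
  \int_Ke^{it\Omega}e^{is\Omega}\,dr=\abs K\,\beta(t+s)\to0\qquad\text{as }t\to\pm\infty .
\]
Thus $e^{it\Omega}\mathbf 1_K\to0$ weak-$*$, and so $e^{it\Omega}a\to0$ in $Q$ for every $a\in Q$. By Proposition~\ref{prop:smooth}, $S_tu\to\bar u_2$ in $C^\infty$ for every $u\in\K_2$.
\end{proof}

\appendix

\section{Mixing solutions as limits of periodic ones}\label{sec:periodic}

Conjecture (R1) describes the union of all limit sets as a weak attractor made of precompact orbits. We show here that the description fails for the closure of this union.

\begin{proposition}\label{prop:periodic}
Every circle flow is a uniform limit of circle flows that generate time-periodic solutions, have uniformly bounded vorticities, and have the same value of $\Omega(1)$.
\end{proposition}

\begin{proof}
Let $a\in\B_\kappa$ and fix $\vartheta\in(\kappa,1)$. On the intervals $[j/n,(j+\vartheta)/n]$, for $0\le j<n$, put
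\[
  \Omega_n=\frac{\lfloor n\Omega(j/n)\rfloor}n,\qquad b_n=\frac n\vartheta\int_{j/n}^{(j+1)/n}a\,dr .
\]
On the remaining intervals let $b_n=0$, and interpolate $\Omega_n$ affinely with $\Omega_n(1)=\Omega(1)$. Then $b_n\in\B_{\kappa/\vartheta}$, $d(b_n,a)\le2/n$, and $\Omega_n\to\Omega$ uniformly. By Lemma~\ref{lem:cont}, $u_{\Omega_n,b_n}\to u_{\Omega,a}$ uniformly. Since $\abs{\Omega_n'}\le(\norm{\Omega'}_{L^\infty}+1)/(1-\vartheta)$, the vorticities are uniformly bounded by Lemma~\ref{lem:kin}. Finally, $e^{it\Omega_n}b_n$ has period $2\pi n$ in $t$.
\end{proof}

A periodic solution lies in its own limit set. Apply the proposition with $\Omega(1)=0$ and $a\Omega'\not\equiv0$, and recall Theorem~\ref{thm:spectral}(ii). It follows that, on every $M$, the weak-$*$ closure of the union of all vorticity limit sets contains orbits that are not precompact.

\begin{thebibliography}{99}

\bibitem{AbYa} A.~A. Abrashkin and E.~I. Yakubovich, \emph{Planar rotational flows of an ideal fluid}, Soviet Phys. Dokl. \textbf{29} (1984).

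\bibitem{Ar} V.~I. Arnold, \emph{Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits}, Ann. Inst. Fourier \textbf{16} (1966).

\bibitem{BeMa} J.~Bedrossian and N.~Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem{BeHaMa} M.~Berti, Z.~Hassainia, and N.~Masmoudi, \emph{Time quasi-periodic vortex patches of Euler equation in the plane}, arXiv:2202.06215.

\bibitem{CrFa} N.~Crouseilles and E.~Faou, \emph{Quasi-periodic solutions of the 2D Euler equation}, arXiv:1203.3565.

\bibitem{DrEl} T.~D. Drivas and T.~M. Elgindi, \emph{Singularity formation in the incompressible Euler equation in finite and infinite time}, arXiv:2203.17221.

\bibitem{El} T.~M. Elgindi, \emph{Dynamics of ideal fluid flows}, arXiv:2511.16254.

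\bibitem{EnFeRu} A.~Enciso, A.~J. Fern\'andez, and D.~Ruiz, \emph{Uniformly rotating Euler flows with compactly supported velocity}, arXiv:2511.12293.

\bibitem{EnPeTo} A.~Enciso, D.~Peralta-Salas, and F.~Torres de Lizaur, \emph{Quasi-periodic solutions to the incompressible Euler equations in dimensions two and higher}, arXiv:2209.09812.

\bibitem{FrMo} L.~Franzoi and R.~Montalto, \emph{Time almost-periodic solutions of the incompressible Euler equations}, arXiv:2312.10514.

\bibitem{HePr} P.~Heslin and S.~C. Preston, \emph{Exact non-stationary solutions of the Euler equations in two and three dimensions}, arXiv:2602.13929.

\bibitem{IoJi1} A.~D. Ionescu and H.~Jia, \emph{Axi-symmetrization near point vortex solutions for the 2D Euler equation}, Comm. Pure Appl. Math. \textbf{75} (2022).

\bibitem{IoJi2} A.~D. Ionescu and H.~Jia, \emph{Non-linear inviscid damping near monotonic shear flows}, Acta Math. \textbf{230} (2023).

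\bibitem{Kah} J.-P. Kahane, \emph{Some random series of functions}, 2nd ed., Cambridge University Press, 1985.

\bibitem{KaWe} Y.~Katznelson and B.~Weiss, \emph{When all points are recurrent/generic}, Ergodic Theory and Dynamical Systems I, Birkh\"auser, 1981.

\bibitem{Kau} R.~Kaufman, \emph{A functional method for linear sets}, Israel J. Math. \textbf{5} (1967).

\bibitem{Ke} O.-H. Keller, \emph{Die Homoiomorphie der kompakten konvexen Mengen im Hilbertschen Raum}, Math. Ann. \textbf{105} (1931).

\bibitem{KhMiSh} B.~Khesin, G.~Misio{\l}ek, and A.~Shnirelman, \emph{Geometric hydrodynamics in open problems}, arXiv:2205.01143.

\bibitem{LiYo} T.-Y. Li and J.~A. Yorke, \emph{Period three implies chaos}, Amer. Math. Monthly \textbf{82} (1975).

\bibitem{MaZh} N.~Masmoudi and W.~Zhao, \emph{Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. \textbf{199} (2024).

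\bibitem{MoPe} K.~Modin and M.~Perrot, \emph{Eulerian and Lagrangian stability in Zeitlin's model of hydrodynamics}, arXiv preprint, May 2023.

\bibitem{MoVi1} K.~Modin and M.~Viviani, \emph{A Casimir preserving scheme for long-time simulation of spherical ideal hydrodynamics}, J. Fluid Mech. \textbf{884} (2020), A22.

\bibitem{MoVi2} K.~Modin and M.~Viviani, \emph{Two-dimensional fluids via matrix hydrodynamics}, arXiv:2405.14282.

\bibitem{Sh} A.~Shnirelman, \emph{On the long time behavior of fluid flows}, Procedia IUTAM \textbf{7} (2013).

\bibitem{SmRo} R.~A. Smith and M.~N. Rosenbluth, \emph{Algebraic instability of hollow electron columns and cylindrical vortices}, Phys. Rev. Lett. \textbf{64} (1990).

\bibitem{Su} I.~Suleiman, \emph{Dense orbits for scale-invariant rotationally symmetric solutions of the 2D Euler equations}, arXiv:2609.20674.

\bibitem{Sv} V.~\v Sver\'ak, \emph{Selected topics in fluid mechanics}, course notes, University of Minnesota, 2011.

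\bibitem{To} F.~Torres de Lizaur, \emph{Chaos in the incompressible Euler equation on manifolds of high dimension}, Invent. Math. \textbf{228} (2022).

\bibitem{Yu} V.~I. Yudovich, \emph{Non-stationary flow of an ideal incompressible liquid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963).

\bibitem{Ze} V.~Zeitlin, \emph{Finite-mode analogs of 2D ideal hydrodynamics: coadjoint orbits and local canonical structure}, Physica D \textbf{49} (1991).

\end{thebibliography}

\end{document}
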